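\documentclass[11pt, letterpaper]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\paragraphname}[1]{\vspace{0.75em}\noindent\textbf{#1.}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Old}{\mathrm{Old}}
\newcommand{\New}{\mathrm{New}}
\newcommand{\Err}{\mathrm{Err}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}

\title{Polylogarithmic Distortion for a Union of Euclidean Metric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

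\allowdisplaybreaks
\begin{document}

\maketitle

\begin{abstract}
We prove that every metric space covered by $k$ Euclidean sets embeds into Hilbert space with distortion $O(\log^{3/2} k)$.
The best previous bound, due to Chakarov, Mahabadi, Makarychev and Vakilian (2026), was $O(k^{1.128}\log k)$, and the known lower bound is $\Omega(\log k)$.
It is essential that the sets are isometrically Euclidean.
If each set only embeds with distortion $1+\eps$, where $0<\eps\le 1$, we show that the worst-case distortion of the union lies between $k^{\eps/2}$ and $O(k^{3\eps}\log^{3/2}k)$.
The lower bound answers a question of Mendel and Naor (2013) in the negative.
The main step in the upper bound is that a union of $k$ Euclidean sets has Markov type~$2$ with constant $O(\log k)$.
\end{abstract}

\section{Introduction}

Suppose that a metric space $(X,d)$ is covered by sets $U_1,\dots,U_k$, each isometric to a subset of~$\ell_2$.
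How well does $X$ embed into $\ell_2$?
For singletons the answer is $\Theta(\log k)$, by Bourgain's Theorem~\cite{Bou85} and the lower bound of Linial, London and Rabinovich~\cite{LLR95}.
For larger sets it is not obvious that any bound in terms of $k$ exists.
Makarychev and Makarychev~\cite{MM16} proved one for $k=2$, and induction turns it into $2^{O(k)}$.
Earlier, Mendel and Naor~\cite{MN13a} had asked whether a union of $k$ sets, each of Euclidean distortion at most $D$, always has distortion $O(\log k)f(D)$ for some function~$f$.

Recently, Chakarov, Mahabadi, Makarychev and Vakilian~\cite{CMMV26} gave the first polynomial bound, $O(k^{1.128}\log k)$.
They improved it to $O(k^{0.895}\log k)$ when each $U_i$ is still Euclidean after any one point of $X$ is added to it, and to $O(\log k)$ when any two points may be added.
Without the two-point hypothesis, the upper and lower bounds remained exponentially far apart.

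\smallskip
We reduce this gap to a factor of $O(\sqrt{\log k})$, with no additional hypothesis.
We also show that polynomial growth in $k$ does occur once the sets have any fixed distortion $D>1$.

\subsection{Model and Main Results}

\noindent\textbf{Distortion.}
We write $c_2(X)$ for the infimum of those $D$ for which some $f:X\to\ell_2$ satisfies $d(x,y)\le\norm{f(x)-f(y)}\le D\,d(x,y)$ for all $x,y\in X$.
A set is \emph{Euclidean} if it has such a map with $D=1$.
For $k\ge2$ and $D\ge1$, let
\[
    \Gamma_k(D)=\sup\{c_2(X): X=U_1\cup\dots\cup U_k \text{ and } c_2(U_i)\le D \text{ for all } i\}.
\]

\begin{theorem}\label{thm:main}
    If a metric space $X$ is a union of $k\ge2$ Euclidean sets, then $c_2(X)=O(\log^{3/2}k)$.
    More generally, for $1\le D\le 2$,
    \[
        \Gamma_k(D)=O\bigl(k^{D^2-1}\log^{3/2}k\bigr).
    \]
\end{theorem}

This improves the asymptotic bounds of Theorems~1.2 and~1.3 of~\cite{CMMV26}.
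For $D\le1.45$ it also improves Theorem~1.7 there, in which the exponent of $k$ always exceeds $1.127$.
We do not determine whether $\Gamma_k(1)=O(\log k)$.

\paragraphname{Lipschitz extension}
It is shown in~\cite{CMMV26} that Lipschitz maps $U_i\to\ell_2$ extend to $X$ at the cost of a factor $O(k^{1.128})$, and that a factor $\Omega(\sqrt{\log k})$ is sometimes necessary.
We obtain a logarithmic bound, valid for every subset of $X$.

\begin{theorem}\label{thm:extension}
    Let $X$ be a finite union of $k\ge2$ finite Euclidean sets, and let $A\subseteq X$ be nonempty.
    Every $f:A\to\ell_2$ has an extension $F:X\to\ell_2$ with $\Lip(F)\le O(\log k)\Lip(f)$.
\end{theorem}

\paragraphname{Sets with constant distortion}
The power of $k$ in Theorem~\ref{thm:main} cannot be removed for any $D>1$.

\begin{theorem}\label{thm:lower}
    For all $D>1$ and $n\ge1$ we have $\Gamma_{2^n}(D)\ge D\bigl(\frac{1+D}{2}\bigr)^n$.
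    Consequently, for all $k\ge2$,
    \[
        \Gamma_k(D)\ge k^{\log_2((1+D)/2)}.
    \]
\end{theorem}

Thus the question of Mendel and Naor has a negative answer.
For $0<\eps\le1$, Theorems~\ref{thm:main} and~\ref{thm:lower} together give
\[
    k^{\eps/2}\le\Gamma_k(1+\eps)\le O\bigl(k^{3\eps}\log^{3/2}k\bigr).
\]
The case $n=1$ gives $\Gamma_2(D)\ge D(D+1)/2$, so the bound $\Gamma_2(D)\le 7D^2+4D$ of~\cite{MM16} has the right order in $D$.

\subsection{Technical Overview}

\noindent\textbf{Markov type of the union.}
From~\cite{CMMV26} we take the plan of bounding the energy of a weighted graph while the sets are removed one at a time, averaging over the set that is removed.
Their estimate for one removal can increase the energy of the affected edges by a constant factor, and these factors multiply to a power of $k$.
In Section~\ref{sec:markov} we replace that loss by an additive error, which depends on how far the endpoints of the affected edges are from the removed set.

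To make the errors summable, we do not delete vertices outright.
We observe the random walk on the graph at a rate $m(x)$ that depends on its position, and we lower this rate near the set being removed (Lemma~\ref{lem:thinning}).
Distance to a set is a real-valued Lipschitz function, so its size at the next observation can be bounded with no assumption on the geometry of $X$ (Lemma~\ref{lem:tail}).
With rates adapted to the sorted distances from $x$ to the $k$ sets (Lemma~\ref{lem:masses}), the total error is $O(\log^2k)$ times the initial energy.

\paragraphname{From Markov type to distortion}
In Section~\ref{sec:embedding}, duality turns this bound into Lipschitz extensions.
The extensions also stay close to the original map at the nearest point of its domain.
This extra property lets us combine $k$ of them at a cost of $O(\sqrt{\log k})$, where the composition theorem of~\cite{CMMV26} costs $O(\log k)$.

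\paragraphname{Lower bound}
Section~\ref{sec:lower} starts from two ways of dividing a unit segment in two: the first part has length $\theta=1/(1+D)$, or the second part has.
Corresponding parts differ in length by a factor $D$, but the total lengths agree.
A walk that crosses each part in the metric in which it is short pays only $2\theta<1$.
We realize this saving at $n$ widely separated scales, with one set for each sequence of $n$ choices.
Each set is distorted by $D$ only once at any given scale, whereas the savings multiply.

\subsection{Related Work}

\noindent\textbf{Markov type.}
Ball~\cite{Bal92} introduced Markov type and showed by duality that it controls Lipschitz extension; see also~\cite{NPSS06,MN13b}.
Lemma~\ref{lem:extension} is a version of his argument with an additional constraint at each point.
The use of a random order, in which the $r$-th set is the nearest so far with probability $1/r$, comes from~\cite{CKR05,FRT04}.

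\paragraphname{Unions of metric spaces}
Unions have also been studied for ultrametrics~\cite{MN13a}, for $L_1$~\cite{OR21}, and for metric type~\cite{KK26}.
For two Euclidean sets the distortion lies between $3$~\cite{MM16} and $3.997$~\cite{CMMV26}, and we do not improve these constants.
Our lower bound applies Enflo's cube inequality~\cite{Enf69} at each scale, and it uses an interpolation between the $\ell_1$ and $\ell_2$ norms similar to the one in~\cite[Section~5]{CMMV26}.

\section{Markov Type of a Union of Euclidean Sets}
\label{sec:markov}

\subsection{Preliminaries}

A separable metric space embeds into $\ell_2$ with distortion $K$ if all its finite subsets do~\cite[Lemma~2.9]{MM16}, and our hypotheses pass to subsets.
We therefore assume that $X$ is finite and that the $U_i$ are nonempty, repeating a set if necessary.
Let $H=\sum_{j=1}^k1/j\le1+\ln k$.
In Sections~\ref{sec:markov} and~\ref{sec:embedding}, all implicit constants are absolute.

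\paragraphname{Energy}
A \emph{weighted graph} is a symmetric function $G:X\times X\to[0,\infty)$.
Its Laplacian is $(Lu)(x)=\sum_yG(x,y)(u(x)-u(y))$.
For $u:X\to\ell_2$, put
\[
    \calE_G(d^2)=\frac12\sum_{x,y}G(x,y)d(x,y)^2,\qquad
    \calE_G(u)=\frac12\sum_{x,y}G(x,y)\norm{u(x)-u(y)}^2 .
\]
We also put $\mu(x)=\sum_yG(x,y)d(x,y)^2$, so that $\sum_x\mu(x)=2\calE_G(d^2)$.

\paragraphname{Resolvents}
We identify functions on $X$ with diagonal matrices.
For a \emph{mass function} $m:X\to(0,\infty)$, let
\[
    P_m=(L+m)^{-1}m,\qquad G_m=mP_m .
\]
The matrix $L+m$ is positive definite with nonpositive off-diagonal entries, so its inverse is entrywise nonnegative.
As $(L+m)\one=m\one$, the matrix $P_m$ is stochastic.
Hence $G_m$ is a weighted graph with row sums $m(x)$.
Completing the square gives
\begin{equation}\label{eq:variational}
    \calE_{G_m}(u)=\min_{v:X\to\ell_2}\Bigl(\calE_G(v)+\sum_xm(x)\norm{u(x)-v(x)}^2\Bigr),
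\end{equation}
with the minimum attained at $v=P_mu$.

\begin{definition}
    $M(X)$ is the least $M\ge1$ such that $\calE_{G_m}(d^2)\le M^2\calE_G(d^2)$ for all weighted graphs $G$ and all mass functions $m$.
\end{definition}

This is the resolvent form of Ball's Markov type~$2$ inequality.
The goal of this section is the following bound.

\begin{theorem}\label{thm:markov}
    Let $X=U_1\cup\dots\cup U_k$, where $k\ge2$ and $c_2(U_i)\le D\le2$ for all $i$.
    Then $M(X)=O(k^{D^2-1}\log k)$.
\end{theorem}

\subsection{Lowering the mass near one set}

Fix $G$ and $m$.
For $h:X\to[0,\infty)$ and $f:X\to[0,1]$, define
\[
    \calN(f)=\sum_{x,y}G_m(x,y)f(x)\bigl(h(x)^2+h(y)^2\bigr).
\]

\begin{lemma}\label{lem:thinning}
    Let $U\subseteq X$ be nonempty with $c_2(U)\le D\le2$, and suppose that $h\ge d(\cdot,U)$.
    Let $\alpha:X\to[0,1)$, and put $m'=(1-\alpha)m$ and $W=\{\alpha>0\}$.
    Let $B=\sum_{x\in W,\,y\in X}G_m(x,y)d(x,y)^2$.
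    Then, for every $\eps>0$,
    \[
        \calE_{G_{m'}}(d^2)\le\calE_{G_m}(d^2)+(D^2-1)B+O(\Err),
        \quad\text{where}\quad
        \Err=\eps B+\eps\calN(\one_W)+\frac{\calN(\alpha^2)}{\eps}.
    \]
\end{lemma}

\begin{proof}
    Let $\Phi:X\to\ell_2$ be a nearest-point map $X\to U$ followed by a non-contracting $D$-Lipschitz embedding of $U$.
    Put $\sigma(x,y)=\norm{\Phi(x)-\Phi(y)}$ and $s(x,y)=h(x)+h(y)$.
    Then
    \begin{equation}\label{eq:compare}
        d\le\sigma+s,\qquad\sigma\le D(d+s).
    \end{equation}
    We also note that $\calN(\alpha)\le\Err$, because $\alpha\le\eps\one_W+\alpha^2/\eps$.

    We first describe $G_{m'}$ by a random walk.
    From $L+m'=(L+m)(I-P_m\alpha)$ we get
    \[
        P_{m'}=\sum_{p\ge0}(P_m\alpha)^pP_m(1-\alpha).
    \]
    Let $(Z_t)_{t\ge0}$ be the Markov chain with transition matrix $P_m$, started from the stationary measure~$m$.
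    We do not normalize this measure, and in this proof $\E$ denotes the resulting integral.
    Given the chain, \emph{delete} each time $t$ independently with probability $\alpha(Z_t)$, and \emph{keep} it otherwise.
    If $T$ is the first kept time after $0$, then $G_{m'}(x,y)$ is the measure of the event that $0$ is kept, $Z_0=x$ and $Z_T=y$.

    The case $T=1$ contributes $K=(1-\alpha)G_m(1-\alpha)$.
    Let $\Old=G_m-K$ and $\New=G_{m'}-K$.
    Both are symmetric and nonnegative, and $\Old(x,y)\le(\alpha(x)+\alpha(y))G_m(x,y)$.
    Write $\Old[c]=\sum_{x,y}\Old(x,y)c(x,y)$, and define $\New[c]$ in the same way.
    Then
    \begin{equation}\label{eq:difference}
        2\calE_{G_{m'}}(d^2)-2\calE_{G_m}(d^2)=\New[d^2]-\Old[d^2].
    \end{equation}
    Since $m'\le m$, \eqref{eq:variational} gives $\calE_{G_{m'}}(\Phi)\le\calE_{G_m}(\Phi)$, that is,
    \begin{equation}\label{eq:hilbert}
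        \New[\sigma^2]\le\Old[\sigma^2].
    \end{equation}

    For the old edges we have $\Old[d^2]\le2B$ and $\Old[s^2]\le4\calN(\alpha)$.
    The inequality $2\alpha ds\le\eps\one_Wd^2+\alpha^2s^2/\eps$ gives $\Old[ds]\le\eps B+2\calN(\alpha^2)/\eps$.
    By \eqref{eq:compare},
    \begin{equation}\label{eq:old}
        \Old[\sigma^2]\le D^2\Old[d^2]+O(\Err).
    \end{equation}

    For the new edges, symmetry gives $\New[s^2]\le4\,\E[\alpha(Z_1)h(Z_0)^2]\le4\calN(\alpha)$.
    It remains to bound $\New[\sigma s]$.
    Let $T'$ be the first kept time after $1$.
    It equals $T$ when $1$ is deleted.
    Given the chain, the deletion of $1$ is independent of $T'$ and of the deletion of $0$.
    Using symmetry again,
    \[
        \New[\sigma s]=2\,\E\bigl[\alpha(Z_1)h(Z_0)\sigma(Z_0,Z_{T'});\ 0\text{ kept}\bigr]
        \le\eps Y+\frac{\calN(\alpha^2)}{\eps},
    \]
    where $Y=\E[\sigma(Z_0,Z_{T'})^2;\ 0\text{ kept},\ Z_1\in W]$.

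    Put $B_\sigma=\sum_{x\in W,\,y\in X}G_m(x,y)\sigma(x,y)^2$.
    By \eqref{eq:compare}, $B_\sigma=O(B+\calN(\one_W))$, and by \eqref{eq:hilbert}, $\New[\sigma^2]\le2B_\sigma$.
    The event that $1$ is deleted contributes $\New[\sigma^2]$ to $Y$.
    When $1$ is kept, we use $\sigma(Z_0,Z_{T'})^2\le2\sigma(Z_0,Z_1)^2+2\sigma(Z_1,Z_{T'})^2$ and stationarity.
    Since $G_{m'}\le G_m+\New$, we obtain
    \[
        Y\le\New[\sigma^2]+2B_\sigma+2\sum_{x\in W,\,y\in X}G_{m'}(x,y)\sigma(x,y)^2\le10B_\sigma .
    \]
    Thus $\New[\sigma s]=O(\Err)$.
    Now \eqref{eq:compare}, \eqref{eq:hilbert} and \eqref{eq:old} give $\New[d^2]\le D^2\Old[d^2]+O(\Err)$.
    Substitute this into \eqref{eq:difference} and use $\Old[d^2]\le2B$.
\end{proof}

\subsection{The distance to a set after one step}

The quantity $\calN(f)$ involves $h$ at both ends of an edge of $G_m$.
The next lemma removes the far end.
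Its proof is an energy estimate of Caccioppoli type.

\begin{lemma}\label{lem:tail}
    Let $h:X\to[0,\infty)$ be $1$-Lipschitz, and let $V:X\to[0,\infty)$ satisfy $m\ge162\,\mu V^2$.
    Then every $f:X\to[0,1]$ satisfies
    \[
        \calN(f)\le4\sum_xm(x)f(x)h(x)^2+41\sum_x\mu(x)e^{-2h(x)V(x)}.
    \]
\end{lemma}

\begin{proof}
    Let $q=P_mf$, so that $0\le q\le1$ and $Lq+mq=mf$.
    By symmetry of $G_m$,
    \[
        \calN(f)=\sum mfh^2+Q,\qquad\text{where }Q=\sum mqh^2 .
    \]
    For $0<t\le1$, define
    \[
        \lambda(t)=2+\ln(1/t),\qquad\phi(t)=1+\frac1{\lambda(t)},\qquad\gamma(t)=t\lambda(t)^2,
    \]
    and set $\phi(0)=1$ and $\gamma(0)=0$.
    The functions $\phi$ and $\gamma$ are continuous and increasing, with $1\le\phi\le3/2$ and $\phi'=1/\gamma$.
    Write $q_x=q(x)$, $h_x=h(x)$ and $\phi_x=\phi(q_x)$.
    Multiplying the equation for $q$ by $h^2\phi(q)$ and summing over $X$ gives
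    \[
        Q\le\frac32\sum mfh^2+\sum_{x,y:\ q_x>q_y}G(x,y)(q_x-q_y)(\phi_yh_y^2-\phi_xh_x^2).
    \]
    For $q_x>q_y$, define $c>0$ by $1/c=1/\phi_y-1/\phi_x$.
    By Cauchy--Schwarz,
    \[
        h_y^2\le(h_x+d(x,y))^2\le\frac{\phi_xh_x^2+c\,d(x,y)^2}{\phi_y}.
    \]
    Since $\phi_x-\phi_y\ge(q_x-q_y)/\gamma(q_x)$, we have $(q_x-q_y)c\le\frac94\gamma(q_x)$.
    Therefore
    \begin{equation}\label{eq:caccioppoli}
        Q\le\frac32\sum mfh^2+\frac94\sum_x\mu(x)\gamma(q_x).
    \end{equation}

    We claim that $\gamma(t)\le36ta^2+9e^{-2a}$ for all $a\ge0$.
    This is clear if $t=0$ or $\lambda(t)\le6a$.
    Otherwise $\gamma(t)=e^2\lambda^2e^{-\lambda}\le e^2\lambda^2e^{-2\lambda/3}e^{-2a}\le9e^{-2a}$.
    Apply the claim with $a=h(x)V(x)$.
    The last term of \eqref{eq:caccioppoli} is then at most $Q/2+\frac{81}4\sum\mu e^{-2hV}$, and rearranging proves the lemma.
\end{proof}

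\subsection{Choosing the masses}

Fix $G$, $m$ and $\delta>0$, and let $h_i=d(\cdot,U_i)+\delta$.
At each point $x$, rank the indices $i\in[k]$ by increasing $h_i(x)$, breaking ties in a fixed way.
Let $\eta_1(x)\le\dots\le\eta_k(x)$ be the sorted values.
Since the sets cover $X$, we have $\eta_1(x)=\delta$.
For $S\subseteq[k]$, let $j_S(x)$ be the least rank of an element of $S$, with $j_\varnothing(x)=k+1$.
Define
\[
    V_S(x)=\sum_{j=j_S(x)}^k\frac1{j\,\eta_j(x)},\qquad m_S=\max\{m,\ 162\,\mu V_S^2\}.
\]
The mass $m_S$ is nondecreasing in $S$, and $m_\varnothing=m$.

Let $i_1,\dots,i_k$ be a uniformly random ordering of $[k]$, and let $S_r=\{i_1,\dots,i_r\}$.
We abbreviate $j_{S_r},V_{S_r},m_{S_r}$ to $j_r,V_r,m_r$, and we put
\[
    \alpha_r=1-m_{r-1}/m_r,\qquad W_r=\{\alpha_r>0\}.
\]
Call $r$ a \emph{record} at $x$ if $i_r$ has the least rank at $x$ among the elements of $S_r$.
Given $S_r$, this has probability $1/r$.
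If $x\in W_r$, then $r$ is a record at $x$ and $m_r(x)=162\,\mu(x)V_r(x)^2$.

\begin{lemma}\label{lem:masses}
    At every point of $X$, and for every $r\in[k]$,
    \[
        \E\bigl[m_r\one_{W_r}h_{i_r}^2\bigr]=O\Bigl(\frac{H^2\mu}r\Bigr),\qquad
        \E\bigl[m_r\alpha_r^2h_{i_r}^2\bigr]=O\Bigl(\frac\mu r\Bigr),\qquad
        \E\,e^{-2h_{i_r}V_r}\le\frac3r .
    \]
\end{lemma}

\begin{proof}
    Fix the point, and let $a$ be the rank of $i_r$, so that $h_{i_r}=\eta_a$.
    At a record, $a=j_r$ and hence $\eta_aV_r\le H$.
    This gives the first bound.

    On $W_r$ we have $\alpha_r\le1-V_{r-1}^2/V_r^2\le2(V_r-V_{r-1})/V_r$.
    With $p=j_{r-1}-1$, it follows that
    \[
        m_r\alpha_r^2\eta_a^2\le648\,\mu\,\eta_a^2(V_r-V_{r-1})^2\le648\,\mu\Bigl(\sum_{j=a}^{p}\frac1j\Bigr)^2 .
    \]
    Given $S_{r-1}$ and the event that $r$ is a record, $a$ is uniform on $[p]$.
    The conditional mean of the last square is
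    \[
        \frac1p\sum_{j,j'\le p}\frac{\min\{j,j'\}}{jj'}=\frac1p\sum_{j,j'\le p}\frac1{\max\{j,j'\}}\le2 .
    \]
    This gives the second bound.

    Finally, $\eta_aV_r\ge\sum_{j=j_r}^a1/j\ge\ln(a/j_r)$, so $e^{-2\eta_aV_r}\le(j_r/a)^2$.
    Records contribute at most $1/r$ to the expectation.
    Given $j_r=j$ and the event that $r$ is not a record, $a$ is uniform on $\{j+1,\dots,k\}$.
    The conditional mean of $(j/a)^2$ is then at most $\frac{j^2}{k-j}\bigl(\frac1j-\frac1k\bigr)=\frac jk$.
    Since $\E j_r=(k+1)/(r+1)\le 2k/r$, the third bound follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:markov}}

\begin{proof}
    Let $e_r=\E\,\calE_{G_{m_r}}(d^2)$, so that $e_0=\calE_{G_m}(d^2)$.
    Apply Lemma~\ref{lem:thinning} to the masses $m_r$ and $m_{r-1}$, with $U=U_{i_r}$, $h=h_{i_r}$ and $\eps=1/H$.
    Denote the quantities in that lemma by $B_r$ and $\calN_r$.

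    Condition on $S_r$.
    This fixes $m_r$, and each $x$ belongs to $W_r$ with probability at most $1/r$.
    Hence $\E B_r\le2e_r/r$.
    Lemma~\ref{lem:tail}, with $V=V_r$, and Lemma~\ref{lem:masses} give
    \[
        \E\Bigl[\frac{\calN_r(\one_{W_r})}H+H\calN_r(\alpha_r^2)\Bigr]=O\Bigl(\frac Hr\Bigr)\calE_G(d^2).
    \]
    So there is an absolute constant $C$ such that
    \[
        e_{r-1}\le\Bigl(1+\frac{2(D^2-1)+C/H}r\Bigr)e_r+\frac{CH}r\,\calE_G(d^2)\qquad(1\le r\le k).
    \]
    The product of the $k$ factors in parentheses is at most $e^{2(D^2-1)H+C}=O(k^{2(D^2-1)})$.
    Therefore
    \[
        \calE_{G_m}(d^2)\le O\bigl(k^{2(D^2-1)}\bigr)\bigl(e_k+CH^2\calE_G(d^2)\bigr).
    \]

    It remains to let $\delta\to0$.
    We have $m_k\ge162\,\mu/\delta^2$, and the rows of $L$ at which $\mu$ vanishes are zero.
    Thus $m_k^{-1}L\to0$, and $m_k-G_{m_k}=L(I+m_k^{-1}L)^{-1}\to L$.
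    The off-diagonal entries of $G_{m_k}$ therefore converge to those of $G$, and $e_k\to\calE_G(d^2)$.
\end{proof}

\section{From Markov Type to Extensions and Embeddings}
\label{sec:embedding}

\subsection{Extensions that stay close to the nearest point}

\begin{lemma}\label{lem:extension}
    Let $A\subseteq X$ be nonempty, let $\pi:X\to A$ be a nearest-point map, and let $f:A\to\ell_2$ be $1$-Lipschitz.
    There is a map $F:X\to\ell_2$ such that
    \[
        \Lip(F)\le\sqrt2\,M(X)\qquad\text{and}\qquad\norm{F(x)-f(\pi(x))}\le2d(x,A)\quad\text{for all }x\in X.
    \]
    In particular, $F$ extends $f$.
\end{lemma}

\begin{proof}
    Put $u=f\circ\pi$, $h=d(\cdot,A)$ and $M=M(X)$.
    Then $\norm{u(x)-u(y)}^2\le2d(x,y)^2+4h(x)^2+4h(y)^2$.
    For any $G$ and $m$, \eqref{eq:variational} shows that $F=P_mu$ satisfies
    \[
        \calE_G(F)+\sum_xm(x)\norm{F(x)-u(x)}^2=\calE_{G_m}(u)\le2M^2\calE_G(d^2)+4\sum_xm(x)h(x)^2 .
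    \]
    This $F$ belongs to the compact convex set $\mathcal F$ of maps from $X$ to the convex hull of $u(X)$.
    Consider the finitely many continuous convex functions on $\mathcal F$ given by
    \[
        \norm{F(x)-F(y)}^2-2M^2d(x,y)^2\qquad\text{and}\qquad\norm{F(x)-u(x)}^2-4h(x)^2 .
    \]
    We have shown that every combination of them with positive coefficients has a nonpositive minimum.
    By continuity, the same holds for nonnegative coefficients.
    By the minimax theorem, a single $F\in\mathcal F$ makes all of them nonpositive.
\end{proof}

\subsection{Combining the extensions}

As in~\cite{CMMV26}, we localize maps with the following consequence of the two-sided Kirszbraun theorem.

\begin{fact}[{\cite[Corollary~14]{BMMM21}; see \cite[Corollary~2.2]{CMMV26}}]\label{fact:psi}
    There is a map $\psi:\ell_2\times[0,\infty)\to\ell_2$ with $\psi(u,0)=0$ for all $u$ and
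    \[
        \norm{\psi(u,a)-\psi(v,b)}=\Theta\bigl(\min\{\norm{u-v}+|a-b|,\ a+b\}\bigr).
    \]
\end{fact}

\begin{theorem}\label{thm:composition}
    Let $X=U_1\cup\dots\cup U_k$, where $k\ge2$ and $c_2(U_i)\le2$ for all $i$.
    Then
    \[
        c_2(X)=O\bigl(M(X)\sqrt{\log k}+\log k\bigr).
    \]
\end{theorem}

\begin{proof}
    In this proof $h_i=d(\cdot,U_i)$.
    Let $f_i$ be a non-contracting $2$-Lipschitz embedding of $U_i$.
    Applying Lemma~\ref{lem:extension} to $f_i/2$ and rescaling, we get an $O(M(X))$-Lipschitz map $F_i$ that is within $4h_i(x)$ of $f_i(\pi(x))$ at each $x$.
    Hence
    \[
        \norm{F_i(x)-F_i(y)}\ge d(x,y)-5h_i(x)-5h_i(y)\ge d(x,y)-10h_i(x)-5|h_i(x)-h_i(y)| .
    \]
    So the map $\varphi_i=F_i\oplus5h_i$ is $O(M(X))$-Lipschitz, and
    \begin{equation}\label{eq:near}
        \norm{\varphi_i(x)-\varphi_i(y)}\ge d(x,y)/3\qquad\text{whenever }h_i(x)\le d(x,y)/20 .
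    \end{equation}

    Let $i_1,\dots,i_k$ be a uniformly random ordering of $[k]$.
    Put
    \[
        R_0=\diam X,\qquad R_r=\min\{R_{r-1},h_{i_r}\},\qquad\Delta_r=R_{r-1}-R_r .
    \]
    Each $\Delta_r$ is $2$-Lipschitz, $R_k=0$, and $\Pr[\Delta_r(x)>0]\le1/r$ for every $x$.
    Define
    \[
        F(x)=\bigoplus_{r=1}^k\psi\bigl(\varphi_{i_r}(x),\ \sqrt H\,\Delta_r(x)\bigr),
    \]
    where the sum is orthogonal.
    We regard $F(x)$ as an element of the Hilbert space of random vectors.

    Fix $x\ne y$.
    The $r$-th summand is $O(M(X)+\sqrt H)$-Lipschitz, and it vanishes at both $x$ and $y$ with probability at least $1-2/r$.
    Thus
    \[
        \E\norm{F(x)-F(y)}^2\le O\bigl(H(M(X)^2+H)\bigr)\,d(x,y)^2 .
    \]

    For the lower bound, let $I$ be the set of $r$ with $\Delta_r(x)>0$ and $R_r(x)\le d(x,y)/20$.
    Since $R_r(x)$ decreases from $\diam X$ to $0$, we have $\sum_{r\in I}\Delta_r(x)\ge d(x,y)/20$.
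    For $r\in I$ we have $h_{i_r}(x)=R_r(x)$, so \eqref{eq:near} applies to $i_r$.
    Fact~\ref{fact:psi} and Cauchy--Schwarz now give
    \[
        \norm{F(x)-F(y)}^2\ge\Omega(1)\sum_{r\in I}\min\{d(x,y)^2,\ H\Delta_r(x)^2\}
        \ge\Omega(1)\min\Bigl\{1,\frac H{|I|}\Bigr\}\,d(x,y)^2 .
    \]
    As $\E|I|\le H$, we have $|I|\le2H$ with probability at least $1/2$.
    Therefore $\E\norm{F(x)-F(y)}^2=\Omega(d(x,y)^2)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:extension}]
    Insert the bound of Theorem~\ref{thm:markov} into Theorem~\ref{thm:composition} and, with $D=1$, into Lemma~\ref{lem:extension}.
\end{proof}

\section{Lower Bound for Sets with Constant Distortion}
\label{sec:lower}

Fix $D>1$ and $n\ge1$, and put
\[
    k=2^n,\qquad\theta=\frac1{1+D},\qquad a=\frac1{2(1-\theta)},\qquad b=\frac1{2\theta}=\frac{1+D}2 .
\]
Then $a<1<b$ and $b/a=D$.
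The construction depends on a large integer $N$.
In this section, asymptotic notation refers to $N\to\infty$ with $D$ and $n$ fixed, and it is uniform in everything else.

\subsection{The metric space}

\noindent\textbf{Points.}
Let $J$ be a set of $2N^{n+1}$ coordinates.
Let $\Omega$ consist of those $x\in\{0,\dots,k\}^J$ for which, for every $1\le s\le n$, at most $2N^s$ entries of $x$ are not divisible by $2^s$.
Our space is
\[
    X=\Omega\times\{0,\dots,k-1\},\qquad\text{covered by the sets }U_i=\Omega\times\{i\}.
\]

\paragraphname{Blocks}
For $0\le s\le n$, a \emph{block of level $s$} is a set $Q=\{t,\dots,t+2^s-1\}\subseteq\{0,\dots,k-1\}$ with $2^s\mid t$.
Number the binary digits $1,\dots,n$, starting from the least significant.
The elements of $Q$ share their digits in positions greater than $s$.
Let $p_Q$ be the probability measure on $\{0,\dots,k-1\}$ under which the digits are independent, the digits $1,\dots,s$ are uniform, and each higher digit agrees with that of $Q$ with probability $\theta$.
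Define $\Phi_Q:\Omega\to\R^J$ by
\[
    \Phi_Q(x)_j=p_Q(\{0,\dots,x_j-1\}).
\]
We write $p_i$ and $\Phi_i$ when $Q=\{i\}$, and we write $Q_*$ for the block of level $n$.

\paragraphname{Norms}
For $R>0$, define a norm on $\R^J$ by
\[
    \norm v_{(R)}=\inf\{\norm{v'}_2+\norm{v''}_1/R:\ v=v'+v''\}\le\norm v_2 .
\]
Pairing $v'+v''$ with $v/\norm v_2$ shows that
\begin{equation}\label{eq:flat}
    \norm v_{(R)}=\norm v_2\qquad\text{whenever }\norm v_2\ge R\norm v_\infty .
\end{equation}

\paragraphname{Distances}
Let $r_s=N^{s/2-1/4}$ and $R_s=N^{s/2-3/8}$ for $1\le s\le n+1$.
Define pseudometrics on $\Omega$ by
\begin{align*}
    \rho_{\{i\}}(x,y) & =\min\{r_1,\ a\norm{\Phi_i(x)-\Phi_i(y)}_2\}, \\
    \rho_Q(x,y) & =\min\{r_{s+1},\ \norm{\Phi_Q(x)-\Phi_Q(y)}_{(R_s)}\}\qquad\text{for $Q$ of level $s\ge1$}, \\
    \rho_*(x,y) & =b\norm{\Phi_{Q_*}(x)-\Phi_{Q_*}(y)}_{(R_{n+1})}.
\end{align*}
For a block $Q$ of level $s\ge0$, let $d_Q((x,i),(y,i'))$ equal $\rho_Q(x,y)$ if both $i,i'$ lie in $Q$, equal $r_{s+1}$ if exactly one does, and equal $0$ if neither does.
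This is a pseudometric on $X$ because $\rho_Q\le r_{s+1}$.
Set
\[
    d((x,i),(y,i'))=\max\Bigl\{\rho_*(x,y),\ \max_Qd_Q((x,i),(y,i'))\Bigr\}.
\]
The blocks of level $0$ separate points, so $d$ is a metric.
Moreover, for $s\ge1$,
\begin{equation}\label{eq:switch}
    d((x,i),(x,i'))\le r_s\qquad\text{if $i$ and $i'$ lie in a common block of level $s$.}
\end{equation}

\subsection{The distortion of each set}

\begin{lemma}\label{lem:fiber}
    Let $x,y\in\Omega$ and $u=\Phi_i(x)-\Phi_i(y)$.
    Then
    \[
        (a-o(1))\norm u_2\le d((x,i),(y,i))\le(b+o(1))\norm u_2 .
    \]
    In particular, $c_2(U_i)\le D+o(1)$.
\end{lemma}

\begin{proof}
    For $1\le s\le n$, let $v^s=\Phi_Q(x)-\Phi_Q(y)$, where $Q$ is the block of level $s$ containing $i$.
    Let $v^{n+1}=bv^n$ and $r_{n+2}=\infty$.
    The distance in question is the largest of the numbers $\min\{r_1,a\norm u_2\}$ and $\min\{r_{s+1},\norm{v^s}_{(R_s)}\}$ for $1\le s\le n+1$.

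    Fix $s$.
    Call $j\in J$ \emph{good} if $2^{s-1}$ divides both $x_j$ and $y_j$, and \emph{bad} otherwise.
    At most $4N^{s-1}$ coordinates are bad.
    We claim that
    \[
        a|u_j|\le|v^s_j|\le b|u_j|\qquad\text{for every good }j.
    \]
    For $s\le n$, the interval between $x_j$ and $y_j$ is a union of blocks of level $s-1$.
    The masses of such a block under $p_Q$ and $p_i$ differ only in the factor for digit $s$, which is $1/2$ under $p_Q$ and $\theta$ or $1-\theta$ under $p_i$.
    This gives the claim.
    For $s=n+1$, good coordinates have $x_j,y_j\in\{0,k\}$, so $v^s_j=bu_j$.
    In addition, every coordinate satisfies $|u_j|\le1$, $|v^s_j|\le b$ and $|v_j^s|\le b^{n+1}|u_j|$.

    For the upper bound, split $v^s$ into its good and bad coordinates.
    By Cauchy--Schwarz,
    \[
        \norm{v^s}_{(R_s)}\le b\norm u_2+\frac{\sqrt{4N^{s-1}}}{R_s}\,b^{n+1}\norm u_2=(b+o(1))\norm u_2 .
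    \]

    The lower bound is immediate if $\norm u_2<r_1$.
    Otherwise choose $s$ with $r_s\le\norm u_2<r_{s+1}$.
    The bad coordinates contribute at most $4N^{s-1}=o(r_s^2)$ to $\norm u_2^2$, so $\norm{v^s}_2\ge(a-o(1))\norm u_2$.
    Since $R_s=o(r_s)$, \eqref{eq:flat} gives $\norm{v^s}_{(R_s)}=\norm{v^s}_2$ for large $N$.
    As $r_{s+1}>\norm u_2$, the term with index $s$ is at least $(a-o(1))\norm u_2$.
\end{proof}

\subsection{Passing from one level to the next}

We use two inequalities in Hilbert space.
The first is Enflo's inequality~\cite{Enf69}: for any map from $\{0,1\}^p$ to a Hilbert space, the mean squared distance between the images of antipodal vertices is at most $p$ times the mean squared length of an edge.
The second concerns a hexagon $v_0,\dots,v_5$, with indices modulo $6$:
\begin{equation}\label{eq:hexagon}
    \sum_{j=0}^2\norm{v_{j+3}-v_j}^2\le2\sum_{j=0}^5\norm{v_{j+1}-v_j}^2 .
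\end{equation}
To see this, put $e_j=v_{j+1}-v_j$ and $g_j=e_j-e_{j+3}$.
The three diagonals are among the four vectors $(\pm g_0\pm g_1+g_2)/2$, whose squared norms add up to $\sum_{j=0}^2\norm{g_j}^2\le2\sum_{j=0}^5\norm{e_j}^2$.

Fix a non-contracting $\Lambda$-Lipschitz map $F:X\to\ell_2$.

\begin{definition}
    A \emph{frame of level $s$} consists of a block $Q=\{t,\dots,t+2^s-1\}$, an index $i\in Q$, a set $S\subseteq J$ with $|S|=2N^{s+1}$, and a vector $z\in\{0,\dots,k\}^{J\setminus S}$.
    We require that, for every $s<s'\le n$, at most $2N^{s'}-|S|$ entries of $z$ are not divisible by $2^{s'}$.

    A \emph{random diagonal} of the frame is the following pair $(x,y)$.
    Both vectors agree with $z$ outside~$S$.
    On a uniformly random half of $S$ we set $(x_j,y_j)=(t,t+2^s)$, and on the other half we set $(x_j,y_j)=(t+2^s,t)$.
    Let $\lambda_s$ be the maximum, over all frames of level $s$, of
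    \[
        \Bigl(\frac1{|S|}\,\E\norm{F(x,i)-F(y,i)}^2\Bigr)^{1/2}.
    \]
\end{definition}

If $s<n$, the requirement for $s'=s+1$ says that all entries of $z$ are divisible by $2^{s+1}$.
If $s=n$, then $S=J$.
In both cases $x,y\in\Omega$.

\begin{lemma}\label{lem:descent}
    For $1\le s\le n$, we have $\lambda_s\le2\lambda_{s-1}+o(1)\Lambda$.
\end{lemma}

\begin{proof}
    Fix a frame $(Q,i,S,z)$ of level $s$, and let $w=N^s$.
    Partition $S$ uniformly at random into $2N$ numbered groups of size $w$.
    Consider the words $\xi\in\{0,1,2\}^{2N}$ with at most one letter $1$.
    Let $x(\xi)$ equal $t+2^{s-1}\xi_g$ on the $g$-th group and agree with $z$ outside $S$.
    All its entries are divisible by $2^{s-1}$, and at most $w$ are not divisible by $2^s$, so $x(\xi)\in\Omega$.
    Let $\bar F(\xi)=F(x(\xi),i)$, regarded as a vector in the Hilbert space of functions of the random partition, with the mean-square norm.
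    The distance $\norm{\bar F(\xi)-\bar F(\xi')}$ does not change when the same permutation of positions is applied to $\xi$ and $\xi'$.

    Suppose first that $\xi'$ is obtained from $\xi$ by exchanging the letter $1$ with another letter.
    Let $S'$ be the union of the two groups involved, and condition on all the other groups.
    Then $(x(\xi),x(\xi'))$ is a random diagonal of a frame of level $s-1$.
    Its set of coordinates is $S'$, its block is one of the two halves of $Q$, and its index is any $i'$ in that half.
    The requirement on this frame holds for $s'=s$ because all entries outside $S'$ are divisible by $2^s$.
    It holds for $s'>s$ because we have fixed only $|S|-|S'|$ further entries.
    By \eqref{eq:switch}, replacing $i'$ by $i$ moves each image by at most $\Lambda r_s$.
    Hence
    \[
        \norm{\bar F(\xi)-\bar F(\xi')}\le\beta,\qquad\text{where }\beta=\sqrt{2w}\,\lambda_{s-1}+2\Lambda r_s .
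    \]

    Suppose next that $\xi$ contains a letter $1$, and that $\xi'$ is obtained by exchanging a $0$ with a $2$.
    Take the six arrangements of $0,1,2$ in the three positions concerned.
    They form a hexagon whose sides alternately exchange $0$ with $1$ and $1$ with $2$.
    Opposite vertices differ by exchanging $0$ with $2$.
    Under $\bar F$, the sides have length at most $\beta$, and the three diagonals have equal length by symmetry.
    So \eqref{eq:hexagon} gives $\norm{\bar F(\xi)-\bar F(\xi')}\le2\beta$.

    Finally, split the $2N$ positions into $N$ pairs.
    Fix the first pair at $(1,2)$, and let each other pair be $(0,2)$ or $(2,0)$.
    These words form a cube of dimension $N-1$.
    Under $\bar F$, its edges have length at most $2\beta$ and its diagonals have equal length.
    By Enflo's inequality, each diagonal has length at most $2\beta\sqrt N$.
    Now change the first pair to $(0,2)$ at one end of a diagonal and to $(2,0)$ at the other.
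    This changes at most $2w$ coordinates at each end, so by Lemma~\ref{lem:fiber} it moves each image by $O(\Lambda\sqrt w)$.
    The resulting pair of points is a random diagonal of the original frame.
    Therefore
    \[
        \sqrt{2Nw}\,\lambda_s\le2\sqrt N\bigl(\sqrt{2w}\,\lambda_{s-1}+2\Lambda r_s\bigr)+O(\Lambda\sqrt w).
    \]
    Since $r_s=N^{-1/4}\sqrt w$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

\begin{proof}
    For a diagonal $(x,y)$ of level $n$, every entry of $\Phi_{Q_*}(x)-\Phi_{Q_*}(y)$ is $\pm1$.
    By \eqref{eq:flat}, $\rho_*(x,y)=b\sqrt{|J|}$.
    As $F$ is non-contracting, $\lambda_n\ge b$.

    Now take a frame of level $0$, so that $Q=\{i\}$ and $|S|=2N$.
    Partition $S$ at random into $N$ pairs, and give each pair the values $(i,i+1)$ or $(i+1,i)$.
    This defines a cube of dimension $N$, and a uniformly random diagonal of it is a random diagonal of the frame.
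    An edge of the cube changes two coordinates between $i$ and $i+1$.
    Since $p_i(\{i\})=\theta^n$, the value of $\rho_{\{i\}}$ on this edge is at most $\sqrt2\,a\theta^n$.
    The value of $\rho_*$, and of $\rho_{Q'}$ for each block $Q'$ of positive level, is at most $2b/R_1=o(1)$.
    Enflo's inequality therefore gives $\lambda_0\le(a\theta^n+o(1))\Lambda$.

    Applying Lemma~\ref{lem:descent} $n$ times, we get
    \[
        b\le\lambda_n\le\bigl(a(2\theta)^n+o(1)\bigr)\Lambda .
    \]
    Hence $c_2(X)\ge(1-o(1))Db^n$, while $c_2(U_i)\le D+o(1)$ by Lemma~\ref{lem:fiber}.
    Running the construction with any $D'\in(1,D)$ in place of $D$, letting $N\to\infty$, and then letting $D'\to D$ gives $\Gamma_{2^n}(D)\ge Db^n$.
    For general $k\ge2$, take $n=\lfloor\log_2k\rfloor$.
    Since $D\ge b$, we obtain $\Gamma_k(D)\ge b^{n+1}\ge k^{\log_2b}$.
\end{proof}

\paragraphname{Generative AI Statement}
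The proofs and the text of this paper were produced by an AI model.

\end{document}
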